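\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\del{\partial}
\def\eps{\varepsilon}
\def\RR{\mathbb{R}}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\mc{\mathcal}
\def\com#1{\quad\textrm{#1}\quad}

\title{Finite Time Blowup at the Vacuum\\ in Lagrangian Gas Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an entropy solution of the one-dimensional Euler equations
of an ideal gas can become unbounded in finite time, although its data
have bounded variation and take values in a compact set of non-vacuum
states. For every $\gamma>1$, every Riemann problem which opens a vacuum
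has isentropic Lipschitz perturbations, of arbitrarily small total
variation, for which the velocity and temperature become infinite at any
prescribed time. The same blowup occurs from shock-free data with a
physical vacuum boundary. It follows that natural vacuum solutions of the
$3\times3$ system cannot always be continued, and that the $BV$ norm of
the data does not bound the velocity, even for solutions which contain no
vacuum.
\end{abstract}

\section{Introduction}

The planar motion of an ideal polytropic gas is governed, in a Lagrangian
frame, by
\begin{equation}\label{euler}
  v_t-u_x=0,\qquad u_t+p_x=0,\qquad
  \Big(\tfrac12u^2+\frac{p\,v}{\gamma-1}\Big)_t+(u\,p)_x=0 .
\end{equation}
Here $x$ is the mass coordinate, $v$, $u$ and $p$ are the specific volume,
velocity and pressure, and $\gamma>1$. The temperature is proportional to
$p\,v$, and the entropy is a multiple of $\log K$, where $K:=p\,v^\gamma$.
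If $K$ is held constant and the third equation is dropped, we get the
$p$-system.

Global solutions of \eqref{euler} exist when the total variation of the
data is small~\cite{Glimm}, or when its product with $\gamma-1$ is
small~\cite{Liu77,Temple}. For large data, a basic question is whether the
amplitude or the variation of a solution can become infinite in finite
time; see~\cite[Section 4]{Bressan}. Blowup is known for specially
constructed systems~\cite{Young,Jenssen,BJ}, which are not models of a
gas. For gas dynamics there are two reasons to expect bounded amplitudes.
The $p$-system has invariant regions, and these give bounded entropy
solutions for all bounded data, with or without vacuum~\cite{LPS}. Also,
smooth solutions of \eqref{euler} have bounded velocity whenever the
entropy has finite variation~\cite{CYZ}.

A large data theory must allow for the vacuum, which is produced by any
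sufficiently expansive jump in the data. The specific volume is then a
measure~\cite{Wagner}. Chen and Frid proved that Riemann solutions with
vacuum are unique and stable in a class of entropy solutions whose
velocity is assumed bounded~\cite{CF}. Miroshnikov and Young introduced
\emph{natural vacuum solutions}, for both the $p$-system and
\eqref{euler}, in which $v$ may contain Dirac masses while $u$ and $p$
stay in $BV$~\cite{MY}. They proposed the Riemann problem with vacuum as
the basic element from which general solutions should be assembled.

In this paper we show that, for the full system, these Riemann solutions
are unstable in the strongest sense. Take any Riemann data which open a
vacuum, and add on one side a suitable Lipschitz compression, without
changing the entropy. The compression may be as weak as we please. It
travels through the rarefaction fan, forms a shock, and reaches the edge
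of the gas with infinite velocity and temperature. Thus both the sup norm
and the total variation of the velocity blow up, for every $\gamma>1$,
from $BV$ data bounded away from vacuum. We know of no earlier proof of
amplitude blowup for \eqref{euler} from such data. With the same data to
the right of the jump, the solution of the $p$-system stays bounded. Near
a vacuum, therefore, the isentropic approximation can fail however weak
the waves are.

The physical mechanism is classical. Gandel'man and
Frank-Kamenetskii~\cite{GF} and Sakurai~\cite{Sakurai} found self-similar
flows in which a shock accelerates without bound as it approaches the
surface of a star. In those flows the shock is present from the start and
has infinite Mach number. The gas ahead of it is at rest with zero
pressure, and has a prescribed density which vanishes like a power. Our
task is to produce this regime from ordinary data. We prove that the
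self-similar flow exists for all $\gamma$, and then perturb it into an
exact solution in which the gas ahead of the shock is a true rarefaction
fan. Finally we use a monotonicity property of the self-similar flow to
trace this solution back to isentropic data containing no shock. In the
last two steps we evolve the equations in $x$ instead of $t$, a device
also used in~\cite{TY}.

In Section~\ref{sec:prelim} we fix notation and state the results.
Section~\ref{sec:self} treats the self-similar shock, and
Section~\ref{sec:exact} perturbs it. In Section~\ref{sec:data} we
construct the data and complete the proofs. Section~\ref{sec:comp}
compares the results with earlier work and says what is not proved.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We set
\[
  c:=\sqrt{\gamma\,p/v},\qquad h:=\frac{2\sqrt{\gamma\,p\,v}}{\gamma-1},
  \qquad w:=u+h,\qquad z:=u-h .
\]
Where the solution is Lipschitz, the third equation of \eqref{euler} is
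equivalent to $K_t=0$. If $K$ is constant, then $c$ is an increasing
function of $h$, and the system becomes
\begin{equation}\label{RI}
  w_t+c\,w_x=0,\qquad z_t-c\,z_x=0 .
\end{equation}
The equations are invariant under translation of $u$, dilation of $(t,x)$,
and the map $(x,v,p)\mapsto(\lambda x,v/\lambda,\lambda p)$, which we use
to normalize $K$. They are also invariant under
\begin{equation}\label{scale}
  (t,x,v,u,p)\mapsto\big(t,\ \mu^{\frac{\gamma+1}{\gamma-1}}x,\
  \mu^{-\frac2{\gamma-1}}v,\ \mu\,u,\ \mu^{\frac{2\gamma}{\gamma-1}}p\big),
  \qquad\mu>0,
\end{equation}
which preserves $K$ and multiplies $w$ and $z$ by $\mu$.

Following~\cite{MY}, a \emph{natural vacuum solution} consists of a
positive measure $\mc V(t)$, whose absolutely continuous part has density
$v$, together with a velocity and an entropy in $BV_{loc}$. These are
absolutely continuous in time with respect to the local total variation
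norm of measures. They satisfy \eqref{euler}, with $\mc V_t$ in place of
$v_t$, as an identity between measures. In addition, $v\to\infty$ at each
point of the support of the singular part of $\mc V(t)$. It is an
\emph{entropy solution} if $K_t\ge0$.

\subsection{Two Flows Adjacent to the Vacuum}

Our shock will run into one of two exact solutions on $x>0$. Both have
$K=1$, and in both the density vanishes like a power $x^b$ with $0<b<1$.
The first is the centered fan with $z=0$,
\begin{equation}\label{fan}
  v=\big(\sqrt\gamma\,t/x\big)^b,\qquad u=h,\qquad p=v^{-\gamma},
  \qquad b=\frac2{\gamma+1},
\end{equation}
which is invariant under \eqref{scale}. Consider Riemann data $U_\ell$,
$U_r$, with positive density and pressure, such that
\begin{equation}\label{vac}
  \Delta:=z_r-w_\ell\ge0 ,
\end{equation}
normalized so that $K_r=1$ and $z_r=0$. The Riemann solution is given by
\eqref{fan} for $0<x<c_rt$, and by $U_r$ for $x\ge c_rt$. There is a
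similar fan in $x<0$, and $\mc V(t)=v\,dx+\Delta\,t\,\delta_0$.

The second is the uniformly accelerated layer
\begin{equation}\label{layer}
  v=x^{-b},\qquad u=T-t,\qquad p=x,\qquad b=1/\gamma .
\end{equation}
Its temperature is proportional to the spatial distance from the
boundary, so the boundary is a \emph{physical vacuum} in the sense
of~\cite{Liu96}.

\subsection{Statement of Results}

\begin{theorem}\label{thm:main}
For each $\gamma>1$ there are $\alpha,\beta\in(0,1)$ with the following
property. Let $U_\ell$ and $U_r$ satisfy \eqref{vac}, and let $T>0$ and
$\eta>0$. Then there is a nonincreasing Lipschitz function
$\varphi:[0,\infty)\to[-\eta,0]$, zero near $x=0$ and constant for large
$x$, such that the data
\[
  U=U_\ell\quad\textrm{for }x<0,\qquad
  (K,w,z)=\big(K_r,\ w_r,\ z_r+\varphi(x)\big)\quad\textrm{for }x>0,
\]
have an entropy natural vacuum solution on $[0,T)$ for which:
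\begin{enumerate}
\item[\rm(a)] There is a point $(t_0,x_1)$, with $0<t_0<T$ and $x_1>0$,
from which a Lax shock runs to $(T,0)$, and a contact discontinuity runs
along $x=x_1$. Away from this point, these two curves and the line $x=0$,
the solution is locally Lipschitz.
\item[\rm(b)] The pressure and density are bounded, while as $t\uparrow T$,
\[
  \|u(t)\|_{L^\infty}\asymp(T-t)^{-\alpha}\com{and}
  \|p\,v\,(t)\|_{L^\infty}\asymp(T-t)^{-2\alpha}.
\]
\item[\rm(c)] The final velocity satisfies $-u(T-,x)\asymp x^{-\beta}$ as
$x\downarrow0$.
\end{enumerate}
\end{theorem}

Here $f\asymp g$ means that $f/g$ lies between two positive constants.
When the vacuum is already present, the data need no jump at all.

\begin{theorem}\label{thm:phys}
Let $\gamma>1$ and $T>0$. There are data on $x>0$ with $K=1$, for which
$u$ and $p>0$ are Lipschitz, are constant for large $x$, and satisfy $u=0$
and $p=x$ near $x=0$, with the following property. The free boundary
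problem $p(t,0)=0$ has an entropy solution on $[0,T)$ satisfying
{\rm(a)--(c)}, for some $\alpha,\beta\in(0,1)$ depending only on $\gamma$.
\end{theorem}

\begin{corollary}\label{cor:cont}
If $\Delta>0$, the solution of Theorem~\ref{thm:main} is not the
restriction of any natural vacuum solution defined on a longer time
interval.
\end{corollary}

\begin{corollary}\label{cor:bound}
For each $\gamma>1$ there is a sequence of isentropic data, with uniformly
bounded variation and values in a fixed compact subset of $\{v>0,\,p>0\}$,
which have entropy solutions $U^j$ on intervals $[0,t_j)\subset[0,1)$ such
that each $U^j$ is bounded away from vacuum and
$\|u^j\|_{L^\infty}\to\infty$.
\end{corollary}

\section{The Self-Similar Shock}\label{sec:self}

\subsection{Scaled Variables}

Fix $b\in(0,1)$. For $0<\beta\le b/3$ we set
\[
  m:=b-2\beta\com{and}n:=1-b+\beta,\com{so that}\beta\le m\com{and}\beta<n .
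\]
Write $r=\log x$, and suppose that the shock passes the particle $x$ at
time $T-x^n\Theta(r)$. Behind it we use the coordinates $(r,s)$, where
$t=T-x^n\Theta(r)\,s$. The shock is then $s=1$, and the final time is
$s=0$. We put
\begin{equation}\label{ansatz}
  v=x^{-b}\,V,\qquad u=-x^{-\beta}\,W,\qquad p=x^m\,P,\qquad C^2:=\gamma P/V .
\end{equation}
The condition $K_t=0$ says that $k:=P\,V^\gamma$ depends only on $r$. With
$N:=n+\Theta'/\Theta$, we have $\del_t=-x^{-n}\Theta^{-1}\del_s$ and
$x\,\del_x=\del_r-Ns\,\del_s$, so the first two equations of \eqref{euler}
become
\begin{equation}\label{pde}
  W_r-Ns\,W_s+\frac{P_s}{\Theta\,C^2}=\beta\,W,\qquad
  P_r-Ns\,P_s+\frac{W_s}{\Theta}=-m\,P .
\end{equation}
The shock has speed $-x^{1-n}\Sigma$, where $\Sigma:=1/(n\Theta+\Theta')$.
Let $(V_-,W_-,P_-)$ be the state ahead of it, scaled as in \eqref{ansatz}.
The Rankine--Hugoniot conditions at $s=1$ are then
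\begin{equation}\label{RH}
  V=\frac{\gamma-1}{\gamma+1}\,V_-+\frac{2\gamma\,P_-}{(\gamma+1)\,\Sigma^2},
  \quad W=W_-+\Sigma\,(V_--V),\quad P=P_-+\Sigma\,(W-W_-).
\end{equation}

In the self-similar problem nothing depends on $r$, and we take
$\Theta=1/n$ and $(V_-,W_-,P_-)=(1,0,0)$. It reads
\begin{equation}\label{ode}
\begin{gathered}
  V'+s\,W'=-\frac\beta n\,W,\qquad W'-s\,P'=-\frac mn\,P,\qquad
  P\,V^\gamma=\textrm{const},\\
  V(1)=\frac{\gamma-1}{\gamma+1},\qquad W(1)=P(1)=\frac2{\gamma+1}.
\end{gathered}
\end{equation}
This system is singular at the sonic point, where $sC=1$. As
in~\cite{GF,Sakurai}, the exponent $\beta$ is determined by requiring the
solution to pass smoothly through that point.

\subsection{Existence and Monotonicity}

\begin{lemma}\label{lem:self}
For each $\gamma>1$ and $b\in(0,1)$ there is $\beta\in(0,b/3)$ for which
\eqref{ode} has a positive solution $(V_0,W_0,P_0)$, real analytic on
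$[0,1]$. It satisfies
\begin{equation}\label{mono}
  W_0'<0\com{on}[0,1].
\end{equation}
The function $X=s^2C_0^2$ has $X'>0$ on $(0,1]$, and equals $1$ at a single
point $s_*\in(0,1)$.
\end{lemma}

\begin{proof}
Let a dot denote $-s\,d/ds$, and set
\[
  X=\frac{\gamma\,s^2P}V,\qquad y=\frac m\beta\,\frac{s\,P}W,\qquad
  Z=\frac{n\,\dot V}V .
\]
The two differential equations in \eqref{ode} are equivalent to
\begin{equation}\label{alg}
  \frac{n\,\dot W}W=\beta-\frac{\beta\,\gamma\,y\,Z}{m\,X}\com{and}
  \gamma\,y\,(X-1)\,Z=m\,X\,(y-1).
\end{equation}
Since $n\dot P/P=-\gamma Z$, it follows that
\begin{equation}\label{XY}
  \frac{n\,\dot X}X=-2n-(\gamma+1)Z,\qquad
  \frac{d\log y}{d\log X}=F:=
  \frac{n+\beta+\gamma Z\big(1-\frac{\beta\,y}{m\,X}\big)}{2n+(\gamma+1)Z}.
\end{equation}
At $s=1$ we need $X=X_1:=2\gamma/(\gamma-1)$ and $y=m/\beta$. Note that if
$Z\ge0$ and $y>0$, then
\[
  F\le F_0:=\max\Big\{\frac{n+\beta}{2n},\ \frac\gamma{\gamma+1}\Big\}<1,
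\]
and that $F>0$ if in addition $y\le X$ or $Z=0$.

We start at the sonic point $X=y=1$, and take $Z$ as the unknown. With
$\chi=1-1/X$, the second relation in \eqref{alg} is
$1/y=1-\gamma\chi Z/m$, so \eqref{XY} becomes
\[
  \chi\,\frac{dZ}{d\log X}=\Phi(X,Z):=\frac{m\,F}{\gamma\,y}-\frac ZX .
\]
The product $\big(2n+(\gamma+1)Z\big)\,\Phi(1,Z)$ is a concave quadratic
in $Z$ which is positive at $Z=0$. Hence $\Phi(1,\cdot)$ has exactly one
positive root $Z_*$, and $\del_Z\Phi(1,Z_*)<0$. This derivative is not a
positive integer, so the theorem of Briot and Bouquet~\cite{Hille} gives a
unique solution with $Z(1)=Z_*$ which is analytic near $X=1$. It depends
continuously on $\beta$, and $y'(1)=F\in(0,1)$.

For $X>1$ the solution enters the region $1<y<X$. There $Z>0$ and $0<F<1$,
so $y$ increases and $y/X$ decreases. It therefore stays in this region for
all $X>1$. In particular, $y(X_1)$ is a continuous function of $\beta$ with
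values in $(1,X_1)$. On the other hand, $m/\beta$ equals $1$ at
$\beta=b/3$ and tends to infinity as $\beta\to0$. Hence $y(X_1)=m/\beta$
for some $\beta\in(0,b/3)$, which we now fix.

For $X<1$ the solution enters the region $X<y<1$, where again $Z>0$. As
$X$ decreases it cannot reach $y=1$, because $F>0$ there. The bound
$F\le F_0$ gives $y\ge X^{F_0}$. So the solution extends to all $X>0$, and
$Z=O(X^{1-F_0})$ as $X\to0$.

We recover $X(s)$ from the first equation of \eqref{XY}, with $X(1)=X_1$.
It is defined on $(0,1]$, with $X'>0$ and $X\le X_1s^2$. We then obtain
$V$ from $n\dot V=ZV$, then $P$ from the constancy of $PV^\gamma$, and then
$W$ from $y$. This solves \eqref{ode} on $(0,1]$. Since $Z/s$ is
integrable, $V$ and $P$ have finite positive limits at $s=0$. Solving
\eqref{ode} for the derivatives gives
\[
  n\,(1-X)\,V'=m\,s\,P-\beta\,W,\qquad
  n\,(1-X)\,W'=-m\,P+\beta\,s\,C^2\,W .
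\]
The second equation is linear in $W$, so $W$ also has a limit at $s=0$.
The system is regular there, so the solution is analytic up to $s=0$, and
$W'(0)=-mP(0)/n<0$. Finally, by \eqref{alg},
\[
  \frac{n\,\dot W}W=\beta\,\Big(1-\frac{y-1}{X-1}\Big)>0\com{on}(0,1],
\]
the quotient being $y'(1)<1$ at the sonic point. This proves
\eqref{mono}, and with it the positivity of $W(0)$.
\end{proof}

The inequality $1<m/\beta<X_1$ locates the exponent: at the shock, $|u|$
grows like the density to the power $-\beta/b$, where
\[
  \frac{\gamma-1}{4\gamma-2}<\frac\beta b<\frac13 .
\]

\section{A Shock Running into the Vacuum}\label{sec:exact}

We now let the state ahead of the shock be \eqref{fan} or \eqref{layer}.
We take the corresponding value of $b$, and $\beta$ from
Lemma~\ref{lem:self}. In both cases the scaled state on the curve
$t=T-x^n\Theta$ is an analytic function of $\Theta$ and of a small
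parameter $\eps=x^\omega$. For the fan we take $T=\gamma^{-1/2}$ and
$\omega=n$. With $q=1-\eps\,\Theta/T$, this gives
\begin{equation}\label{Afan}
  (V_-,W_-,P_-)=\Big(q^b,\ -\frac{2\sqrt\gamma}{\gamma-1}\,\eps\,q^{b-1},\
  \eps^2q^{-\gamma b}\Big).
\end{equation}
For the layer we take $\omega=n+\beta$, which gives
\begin{equation}\label{Alayer}
  (V_-,W_-,P_-)=(1,\ -\eps\,\Theta,\ \eps).
\end{equation}
At $\eps=0$, both reduce to $(1,0,0)$ for every $\Theta$.

\begin{proposition}\label{prop:shock}
In either case there are $r_1\in\RR$, smooth functions $\Theta(r)$ and
$k(r)$, and a $C^1$ solution $(W,P)$ of \eqref{pde} on
$(-\infty,r_1]\times[0,1]$ which satisfies \eqref{RH} exactly. As
$r\to-\infty$,
\[
  \Theta\to1/n,\qquad\Theta'\to0,\qquad k\to k_0:=P_0V_0^\gamma,\qquad
  (W,P)(r,\cdot)\to(W_0,P_0)\ \textrm{ in }C^1[0,1].
\]
\end{proposition}

Once the shock path $\Theta$ is chosen, \eqref{RH} supplies Cauchy data,
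and we can solve \eqref{pde} in the direction of increasing $r$. Errors may
grow exponentially in this evolution, because backward characteristics
accumulate on the sonic line. We therefore first choose $\Theta$ so that
the error is of very high order in $\eps$.

\subsection{The Linearized Problem}

Linearize \eqref{pde}, \eqref{RH} about the self-similar solution, keeping
the state ahead equal to $(1,0,0)$. The coefficients do not depend on $r$,
so we replace $\del_r$ by $\nu\in\mathbb C$. This defines an operator
$\mc L(\nu)$, polynomial in $\nu$. It acts on perturbations
$(\wh W,\wh P,\wh k,\wh\Theta)$, of which the first two are analytic
functions on $[0,1]$ and the last two are numbers. Its values consist of
two analytic functions and three numbers.

\begin{lemma}\label{lem:lin}
For each right-hand side $f$, the equation $\mc L(\nu)\,\wh U=f$ has a
solution which is meromorphic in $\nu\in\mathbb C$ and analytic in
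$s\in[0,1]$.
\end{lemma}

\begin{proof}
The perturbation of $\Sigma$ is $\wh\Sigma=-(n+\nu)\,\wh\Theta$, and we use
it as an unknown in place of $\wh\Theta$. When the state ahead is
$(1,0,0)$, \eqref{RH} makes $W$ proportional to $\Sigma$, and $P$ and $k$
proportional to $\Sigma^2$. Apart from the terms coming from $f$, the
boundary conditions are therefore
\begin{equation}\label{linRH}
  \wh W(1)=W_0(1)\,\wh\Sigma,\qquad\wh P(1)=2P_0(1)\,\wh\Sigma,\qquad
  \wh k=2k_0\,\wh\Sigma .
\end{equation}
We use the last of these to eliminate $\wh k$, which is not differentiated
in \eqref{pde}. In the characteristic variables
$\xi_\pm=\wh W\pm\wh P/C_0$, the differential equations become
\begin{equation}\label{lin}
  \lambda_\pm\,\xi_\pm'+\nu\,\xi_\pm
  =A_\pm\,\xi_++B_\pm\,\xi_-+D_\pm\,\wh\Sigma+f_\pm,\qquad
  \lambda_\pm:=n\,\big(-s\pm1/C_0\big).
\end{equation}
All coefficients are analytic in $s$. The functions $A_\pm$ and $B_\pm$ do
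not depend on $\nu$. The functions $D_\pm$ are rational in $\nu$ and are
bounded for $|n+\nu|\ge1$, since $\wh\Theta$ and $\nu\wh\Theta$ are then
bounded multiples of $\wh\Sigma$. By Lemma~\ref{lem:self}, $\lambda_-<0$,
while $\lambda_+$ vanishes only at $s_*$, with
$\lambda_+'(s_*)=:-\kappa<0$.

Thus $s_*$ is a regular singular point of \eqref{lin}, and we expand in
powers of $s-s_*$. Given $\xi_-(s_*)$ and $\wh\Sigma$, the equation for
$\xi_-$ determines its $j$th coefficient, for $j\ge1$, from earlier ones.
The equation for $\xi_+$ then determines the $j$th coefficient of $\xi_+$,
after division by $\nu-A_+(s_*)-\kappa j$. By the method of
Frobenius~\cite{CL}, the series converges and is meromorphic in $\nu$. It
continues to $[0,1]$, where there are no other singular points. The first
two conditions in \eqref{linRH} are now a $2\times2$ linear system for
$\xi_-(s_*)$ and $\wh\Sigma$, with meromorphic coefficients. It remains to
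show that its determinant is not identically zero.

Let $\nu$ be real and very negative, and consider a real solution with
$f=0$. On $[s_*,1]$ write $\xi_\pm=s^{\nu/n}\zeta_\pm$, and set
$M=\|\zeta_+\|_\infty+\|\zeta_-\|_\infty+|\wh\Sigma|$. Since
$s^{-\nu/n}\le1$, \eqref{lin} gives
\[
  \lambda_\pm\,\zeta_\pm'\pm\frac{\nu}{s\,C_0}\,\zeta_\pm=O(M),
\]
uniformly in $\nu$. At a maximum point of $|\zeta_+|$ we have
$\lambda_+\zeta_+'\zeta_+\le0$, because $\lambda_+(s_*)=0$ and
$\lambda_+(1)<0$. Hence $\|\zeta_+\|_\infty=O(M/|\nu|)$. By \eqref{linRH},
$\zeta_+(1)$ is a fixed positive multiple of $\wh\Sigma$, so $\wh\Sigma$
and $\zeta_-(1)$ are also $O(M/|\nu|)$. At a maximum point of $|\zeta_-|$
other than $s=1$ we have $\lambda_-\zeta_-'\zeta_-\ge0$. Hence
$\|\zeta_-\|_\infty=O(M/|\nu|)$ in every case. For large $|\nu|$ this
forces $M=0$, so the determinant is nonzero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:shock}}

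\paragraph{An approximate solution.}
We look for $U=(W,P,k,\Theta)$ in the form
\[
  U_0+\sum_{j=1}^J e^{j\omega r}\,U_j(r,s),
\]
where $U_0$ is the self-similar solution and each $U_j$ is a polynomial in
$r$ with coefficients analytic in $s$. Substitute this into \eqref{pde}
and \eqref{RH}, using \eqref{Afan} or \eqref{Alayer}. The terms of order
$\eps^j=e^{j\omega r}$ give
\[
  \mc L(\del_r)\big(e^{j\omega r}U_j\big)=e^{j\omega r}F_j ,
\]
where $F_j$ is a polynomial of the same type, determined by
$U_0,\dots,U_{j-1}$. Note that the state ahead enters only through $F_j$,
since it is independent of $\Theta$ when $\eps=0$.

For a term $r^\ell f$ of $F_j$, let $\wh U(\nu)$ be the solution from
Lemma~\ref{lem:lin}, and form
\[
  \frac{\ell\,!}{2\pi i}\oint
  \frac{e^{\nu r}\,\wh U(\nu)}{(\nu-j\omega)^{\ell+1}}\;d\nu ,
\]
over a small circle about $j\omega$. Applying $\mc L(\del_r)$ to this gives
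$e^{j\omega r}r^\ell f$. Since $\wh U$ has at worst a pole at $j\omega$,
the integral is $e^{j\omega r}$ times a polynomial in $r$. Summing over
the terms of $F_j$ and taking real parts, we obtain $U_j$.

Fix a large $J$, and let $\Theta$ be given by the truncated sum. Define
$k(r)$, and the values of $W$ and $P$ at $s=1$, by the exact conditions
\eqref{RH}. These differ from the truncated sums by $O(e^{J\omega r})$,
together with all their derivatives. We add the differences, as functions
of $r$ alone, to the truncated sums for $W$ and $P$. The resulting pair
$(\wt W,\wt P)$ satisfies \eqref{RH} exactly. It satisfies \eqref{pde} up
to an error which is $O(e^{J\omega r})$, with all derivatives, as
$r\to-\infty$.

\paragraph{The exact solution.}
From now on $\Theta$ and $k$ are fixed. With
$H=2\sqrt{\gamma PV}/(\gamma-1)$ and $a_\pm=W\pm H$, the system
\eqref{pde} takes the diagonal form
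\[
  \del_ra_\pm+\Lambda_\pm\,\del_sa_\pm=G_\pm,\qquad
  \Lambda_\pm=-Ns\pm\frac1{\Theta\,C},\qquad
  G_\pm=\beta W\mp\frac{mP}C\pm\frac{H\,k'}{2\gamma\,k}.
\]
Let $\wt a$ correspond to $(\wt W,\wt P)$, and let $R$ be its error in this
system. Near the self-similar solution, $\Lambda_\pm$ is close to
$\lambda_\pm$. As $r$ increases, both families therefore enter $[0,1]$
through $s=1$, and only the $+$ family enters through $s=0$. Both
boundaries are noncharacteristic.

Given $r_0$, we solve for $d=a-\wt a$ on $r\ge r_0$:
\begin{equation}\label{deq}
\begin{gathered}
  \del_rd_\pm+\Lambda_\pm(a)\,\del_sd_\pm
  =G_\pm(a)-G_\pm(\wt a)-\big(\Lambda_\pm(a)-\Lambda_\pm(\wt a)\big)\,
  \del_s\wt a_\pm-\psi(r-r_0)\,R_\pm,\\
  d(r_0,\cdot)=0,\qquad d(r,1)=0,\qquad d_+(r,0)=0 .
\end{gathered}
\end{equation}
Here $\psi$ is smooth, vanishes near $0$, and equals $1$ on $[1,\infty)$,
so all compatibility conditions hold. A smooth solution exists, and can be
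continued as long as $d$ stays small in $C^1$~\cite{LY}.

Let $M_i(r)=\|\del_s^id(r,\cdot)\|_\infty$, and suppose that
$M_0+M_1+M_2$ is small. Where a family enters, we can solve \eqref{deq}
for its normal derivatives. This shows that for $i\le2$, the entering
values of $\del_s^id_\pm$ are
$O\big(e^{J\omega r}+\sum_{l<i}M_l\big)$. Now differentiate \eqref{deq}
$i$ times in $s$ and integrate along characteristics. If
$M_l=O(e^{J\omega r})$ for $l<i$, we get
\[
  M_i(r)\le C_J\,e^{J\omega r}+L\int_{r_0}^rM_i(\rho)\,d\rho,
  \qquad r_0\le r\le r_1 .
\]
Provided $r_1=r_1(J)$ is sufficiently negative, $\wt a$, $\Theta$ and $k$
are close to their self-similar values in $C^4$. The constant $L$ then
depends only on $U_0$, and not on $J$. We choose $J$ with $J\omega>L$. By
Gronwall's inequality, applied for $i=0,1,2$ in turn,
\[
  M_0+M_1+M_2\le C_J'\,e^{J\omega r},
\]
with $C_J'$ independent of $r_0$. After decreasing $r_1$, this justifies
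the smallness assumption on all of $[r_0,r_1]$. The equation bounds the
$r$-derivatives as well. Letting $r_0\to-\infty$ along a subsequence, we
obtain a $C^1$ solution with the stated limits. \qed

\section{Generating the Shock from Isentropic Data}\label{sec:data}

Proposition~\ref{prop:shock} gives a solution in a thin layer $0<x<x_1$,
which the shock enters at the time $t_0=T-x_1^n\,\Theta(\log x_1)$. We
complete it by regarding the gas in $x>x_1$ as a piston. This gas will
keep its original entropy, so it is much colder than the shocked gas. Its
Riemann invariants on $x=x_1$ are then dominated by the velocity, and
\eqref{mono} makes both of them monotone in time.

\subsection{Evolution in the Material Variable}

\begin{lemma}\label{lem:side}
Let $w^\circ(t)$ and $z^\circ(t)$ be nonincreasing, constant for large
positive and for large negative $t$, and Lipschitz on each side of $t_0$.
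Suppose that $w^\circ-z^\circ\ge2h_0>0$. Then \eqref{RI}, with $K=1$, has a
solution on $\{x\ge x_1\}$ which takes these values on $x=x_1$, and which
is locally Lipschitz except at $(t_0,x_1)$. It satisfies $h\ge h_0$,
$w_x\ge0$ and $z_x\le0$. Moreover, at each point,
\begin{equation}\label{feet}
  w(t,x)=w^\circ(t_-)\com{and}z(t,x)=z^\circ(t_+),\com{where}
  \pm(t_\pm-t)\asymp x-x_1 ,
\end{equation}
and where the value at $t_0$ may be any number between the one-sided
limits.
\end{lemma}

\begin{proof}
First suppose the data are smooth. Let $\sigma(h)=1/c$ and
$\del_\pm=\del_x\pm\sigma\,\del_t$, so that \eqref{RI} reads
$\del_+w=\del_-z=0$. This gives \eqref{feet} with $t_-\le t\le t_+$. By
monotonicity,
\[
  2h_0\le w^\circ(t_+)-z^\circ(t_+)\le2h(t,x)\le\sup w^\circ-\inf z^\circ .
\]
As in Lax~\cite{Lax}, the quantities $Q_+=-\sqrt\sigma\,w_t$ and
$Q_-=-\sqrt\sigma\,z_t$ satisfy
\[
  \del_\pm Q_\pm=-\vartheta\,Q_\pm^2,\com{with}
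  \vartheta=-\frac{\sigma'(h)}{2\sqrt\sigma}\ge\vartheta_0>0 .
\]
They are nonnegative on $x=x_1$. Hence they stay nonnegative, decrease
along characteristics, and are at most $1/(\vartheta_0(x-x_1))$. The
solution therefore exists for all $x\ge x_1$, and $w_x$ and $z_x$ have the
stated signs.

In general we mollify the data, which preserves the hypotheses. The bounds
on $Q_\pm$ are uniform on compact sets which avoid $(t_0,x_1)$, so a
subsequence converges to the required solution.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:phys}}

Take the solution of Proposition~\ref{prop:shock}, and return to the
physical variables. For small $x$ we have $\Sigma>0$, $P_-\to0$ and
$C^2/\Sigma^2\to X_1>1$ at $s=1$. So the discontinuity is a compressive
Lax shock, across which $K$ increases.

Let $u^\circ(t)$ and $p^\circ(t)$ be the velocity and pressure on
$x=x_1$. Let $h^\circ$ be the value of $h$ at the pressure $p^\circ$ when
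$K=1$, and set $w^\circ=u^\circ+h^\circ$ and $z^\circ=u^\circ-h^\circ$. For
$t_0<t\le T$ and small $x_1$, \eqref{ansatz}, \eqref{mono} and
Proposition~\ref{prop:shock} give
\[
  -\frac{du^\circ}{dt}\asymp x_1^{-\beta-n},\com{while}
  \frac{dh^\circ}{dt}=O\Big(x_1^{\frac{\gamma-1}{2\gamma}m-n}\Big).
\]
At $t_0$, the velocity $u^\circ$ drops by an amount $\asymp x_1^{-\beta}$,
while the jump in $h^\circ$ is $O(1)$. We fix $x_1$ so small that $t_0>0$,
and that $w^\circ$ and $z^\circ$ both jump down at $t_0$ and decrease on
$(t_0,T]$.

\paragraph{The Riemann problem.}
By the symmetries of \eqref{euler}, we may assume that $K_r=1$, $z_r=0$
and $T=\gamma^{-1/2}$. Apply the scaling \eqref{scale} to the solution in
the layer, and keep the same notation. This leaves the fan \eqref{fan} and
the times $t_0$ and $T$ unchanged. It multiplies $w^\circ$ and $z^\circ$
by $\mu$, and $x_1$ by a positive power of $\mu$. We choose $\mu$ so small
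that
\[
  x_1<c_r\,t_0\com{and}|z^\circ(T)|\le\eta .
\]
The part of the layer with $t\ge t_0$ then lies in the fan of the Riemann
solution. We define our solution to be the Riemann solution for $x\le0$,
and also for $0<x<x_1$ before the shock arrives. Behind the shock we use
Proposition~\ref{prop:shock}.

For $0\le t<t_0$, we now let $w^\circ$ and $z^\circ$ be the values of the
Riemann solution on $x=x_1$. There $z^\circ=0$, and $w^\circ$ is Lipschitz
and nonincreasing, with $w^\circ(0)=w_r$. Extend both functions by
constants outside $[0,T]$. They satisfy the hypotheses of
Lemma~\ref{lem:side}, which defines our solution for $x>x_1$.

The velocity and pressure are continuous across $x=x_1$ for $t\ne t_0$. So
this line carries no wave before $t_0$, and carries a stationary contact
afterwards. The solution is bounded near the point $(t_0,x_1)$, which
therefore contributes nothing to the weak form of \eqref{euler}. At this
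point a centered backward compression focuses, and the shock, the contact
and a centered forward rarefaction emerge. Near $x=0$ we have the Riemann
solution for each $t<T$. For $x>x_1$ the functions $w$ and $z$ are
monotone in $x$. Hence $u$, $p$ and $K$ have uniformly bounded variation
on each interval $[0,T']$ with $T'<T$. Thus we have an entropy natural
vacuum solution, with $\mc V(t)=v\,dx+\Delta\,t\,\delta_0$, which
satisfies~(a).

We next read off the data. At $t=0$ and $x>x_1$, we have $t_-<0$ in
\eqref{feet}, so $w=w_r$. The function $\varphi(x):=z(0,x)$ is
nonincreasing, with values in $[z^\circ(T),0]$. It vanishes near $x_1$, it
is constant for large $x$, and it is Lipschitz because $t_0>0$. For
$0<x\le x_1$ the data equal $U_r$. So the data have the required form.

Finally, at time $t>t_0$ the shock lies at $x\asymp(T-t)^{1/n}$. Between
the shock and the contact, \eqref{ansatz} gives
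\[
  -u\asymp x^{-\beta},\qquad p\,v\asymp x^{-2\beta},\qquad
  p\asymp x^m,\qquad1/v\asymp x^b ,
\]
uniformly up to $t=T$. Elsewhere these four quantities are bounded. This
proves (b) and (c), with $\alpha=\beta/n<1$.

\paragraph{The physical vacuum.}
Here we use the layer \eqref{layer} ahead of the shock, and no scaling is
needed. For $0\le t<t_0$, the function $h^\circ$ is constant and
$u^\circ=T-t$, so $w^\circ$ and $z^\circ$ are again Lipschitz and
decreasing. We extend them by constants outside $[0,T]$ and apply
Lemma~\ref{lem:side}. The data agree with \eqref{layer} on $0<x\le x_1$.
For $x\ge x_1$ they are Lipschitz, have $K=1$ and $h\ge h_0$, and are
eventually constant. After subtracting $T$ from $u$, they have the
required form, and (a)--(c) follow as before. \qed

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:cont}]
Suppose there is a natural vacuum solution which extends ours beyond $T$.
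Since $\mc V$ is continuous in the total variation norm, and has an atom
of size $\Delta\,T>0$ at time $T$, it has an atom at $x=0$ throughout some
interval $[T,T+\delta]$. For almost every $t$ in this interval, the
entropy is locally bounded and $v\to\infty$ as $x\to0$, so $p(t,0+)=0$.
The momentum equation then gives
\[
  \frac d{dt}\int_0^xu(t,x')\,dx'=-p(t,x-)\le0 .
\]
Combining this with (c), we find a constant $c_0>0$ such that
\[
  \frac1x\int_0^xu(t,x')\,dx'\le\frac1x\int_0^xu(T,x')\,dx'
  \le-c_0\,x^{-\beta}
\]
for all small $x$. So $u(t,\cdot)$ is unbounded near $x=0$ for
$T<t<T+\delta$, and it cannot belong to $BV_{loc}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bound}]
Fix a solution from Theorem~\ref{thm:main} with $T=1$, $K_r=1$ and
$z_r=0$. For small $\delta>0$, replace the left state by the state with
$K=1$, $h=h_r$ and $w=2\delta$. These data lie in a fixed compact set and
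have uniformly bounded variation.

The new Riemann problem is solved by two rarefactions with the middle
state $h=\delta$, so it contains no vacuum. Its solution agrees with the
old Riemann solution for $x\ge c_\delta t$, where $c_\delta$ is the sound
speed at $h=\delta$. When $c_\delta<x_1$, our shock first meets the line
$x=c_\delta t$ at a time $t_\delta<1$, and $t_\delta\to1$ as $\delta\to0$.
For $t<t_\delta$, we use the new Riemann solution to the left of this
line, and the solution of Theorem~\ref{thm:main} to its right. The two
agree on the line, so this is an entropy solution, and its density has a
positive lower bound. By (b), its velocity reaches the size
$(1-t_\delta)^{-\alpha}$, which tends to infinity as $\delta\to0$.
\end{proof}

\section{Comparison to Other Blowup Results}\label{sec:comp}

Unbounded cumulation in planar gas flow has been studied in the physical
literature. Besides~\cite{GF,Sakurai}, we mention Zababakhin's work on
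cumulation~\cite{Zab}, and Golubyatnikov's exact solutions, in which a
piston drives a shock into a gas of decreasing density~\cite{Gol}. In
these planar problems the medium which amplifies the shock is part of the
data. In Theorem~\ref{thm:main} it is created by the flow, from two
constant states.

The closest rigorous work concerns Guderley's radial converging shock,
where the amplification is geometric. Jang, Liu and Schrecker constructed
the self-similar profiles by shooting through the sonic point~\cite{JLS},
and Lemma~\ref{lem:self} is a simpler argument of the same kind. Cialdea,
Shkoller and Vicol showed that such a shock can arise from shock-free
data~\cite{CSV}. That is the radial counterpart of the question treated in
Section~\ref{sec:data}.

Our results have the following limitations. The blowup takes place at a
vacuum, which in Theorem~\ref{thm:main} is opened by the initial jump. The
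velocity, the temperature and the Eulerian wave speeds become infinite,
but the densities of mass, momentum and energy per unit length remain
bounded. We do not decide whether a solution with $BV$ data can blow up
while remaining away from the vacuum, nor whether a vacuum can form from
smooth non-vacuum data. For the $p$-system, related questions are studied
in~\cite{BCZ}. Finally, our data are constructed from the solution. We do
not prove that the blowup persists for an open set of data, and we make no
claim of uniqueness among all weak entropy solutions after the shock has
formed.

\end{document}
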